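\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\chara}{char}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\rank}{rank}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
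\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}

\def\mm{{\mathfrak m}}
\def\nn{{\mathfrak n}}
\def\pp{{\mathfrak p}}
\def\qq{{\mathfrak q}}
\def\rr{{\mathfrak r}}
\def\cc{{\mathfrak c}}

\begin{document}

\title{Symbolic powers and multiplicities of properly intersecting ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Symbolic power, sum of ideals, intersection multiplicity, tangent cone, mixed characteristic, tilting, alteration}
\subjclass[2020]{Primary 13H15, 13D22; Secondary 13H05, 14C17}

\begin{abstract}
Let $P$ and $Q$ be prime ideals of complementary dimensions in an arbitrary regular local ring $(R,\mm)$ such that $P+Q$ is $\mm$-primary. We prove that
$$P^{(i)} \cap Q^{(j)} \subseteq \mm^{i+j} \qquad \text{and} \qquad \chi(R/P,R/Q) \ge e(R/P)\,e(R/Q),$$
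where $\chi$ is Serre's intersection multiplicity. Equality holds in the second formula exactly when the two tangent cones meet only at the vertex. The first formula settles conjectures of Kurano and Roberts and of Sather-Wagstaff. The second one is a sharp form of Serre's positivity conjecture. We also prove Sather-Wagstaff's dimension inequality for singular local rings. The results are new in mixed characteristic, where reduction to the diagonal is not available.
\end{abstract}
\maketitle


\section{Introduction}

Let $R$ be a regular ring and let $I$ be a radical ideal of $R$. The {\em $n$-th symbolic power} of $I$ is the ideal
\[
I^{(n)} := \bigcap_{P\in \Min(I)} \big(P^nR_P \cap R\big)
\]
of the elements that vanish to order at least $n$ along every component of $V(I)$.

It is a basic problem to relate the symbolic powers of two ideals $I$ and $J$ to those of $I+J$. H\`a, Nguyen, N.V. Trung and T.N. Trung \cite{HNTT} solved it when $I$ and $J$ are extended from the two factors of a tensor product of algebras over a field. In that case $I^{(i)} \cap J^{(j)} = I^{(i)}J^{(j)}$, and their binomial expansion reads
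\begin{equation}\label{binomial}
(I+J)^{(n)} = \sum_{i+j=n} I^{(i)} \cap J^{(j)}.
\end{equation}

Over a field, tensor products govern all intersections, because the intersection of two subvarieties of an affine space is a linear section of their product. This is the reduction to the diagonal. In mixed characteristic there is no product of the right dimension, and several basic properties of proper intersections were left as conjectures. The aim of this paper is to prove those that concern symbolic powers and multiplicities.

Let $(R,\mm)$ be a regular local ring and let $P,Q$ be prime ideals such that $P+Q$ is $\mm$-primary. Serre \cite{Se} showed that $\dim R/P + \dim R/Q \le \dim R$. We call $P$ and $Q$ {\em complementary} if equality holds. Our first result is the following containment.
\medskip

\noindent{\bf Theorem \ref{containment}.}
{\em Let $P$ and $Q$ be complementary prime ideals of a regular local ring $(R,\mm)$. Then $P^{(i)} \cap Q^{(j)} \subseteq \mm^{i+j}$ for all $i,j \ge 1$.}
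\medskip

The case $j=1$ was conjectured by Kurano and Roberts \cite{KR}. They proved it for rings containing a field, and showed that for ramified rings it would follow from the positivity of intersection multiplicities. The general statement was conjectured by Sather-Wagstaff, who proved it for rings containing a field \cite{SW1,SW3}. To our knowledge, it was open even for power series rings over the $p$-adic integers.

As a consequence, one inclusion of \eqref{binomial} extends to all proper intersections. If $I$ and $J$ are equidimensional radical ideals of a regular ring with $\height(I+J) = \height I + \height J$, then
$$\sum_{i+j=n} I^{(i)} \cap J^{(j)} \subseteq \big(\sqrt{I+J}\,\big)^{(n)}.$$

We derive Theorem \ref{containment} from a dimension inequality for singular rings. It was also conjectured by Sather-Wagstaff and proved for rings containing a field \cite{SW1,SW2}. We write $e(\cdot)$ for the Hilbert--Samuel multiplicity.
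\medskip

\noindent{\bf Theorem \ref{dimension}.}
{\em Let $(A,\mm)$ be a formally equidimensional local ring. Let $P,Q$ be prime ideals such that $P+Q$ is $\mm$-primary and $A/P$, $A/Q$ are analytically unramified. If $e(A) < e(A_P)+e(A_Q)$, then $\dim A/P + \dim A/Q \le \dim A$.}
\medskip

The conjecture of Kurano and Roberts arose from the study of Serre's intersection multiplicity
$$\chi(M,N) := \sum_{i \ge 0} (-1)^i \ell\big(\Tor_i^R(M,N)\big),$$
which is defined for finitely generated $R$-modules with $\ell(M \otimes_R N) < \infty$. Our other main result is the optimal lower bound for this number. Let $C(M)$ denote the union of the components of dimension $\dim M$ of the support of $\gr_\mm M$. For $M = R/P$ this is the tangent cone of $V(P)$.
\medskip

\noindent{\bf Theorem \ref{lower bound}.}
{\em Let $R$ be a regular local ring. Let $M,N$ be nonzero finitely generated $R$-modules with $\ell(M \otimes_R N) < \infty$ and $\dim M + \dim N = \dim R$. Then
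$$\chi(M,N) \ge e(M)\,e(N).$$
Equality holds if and only if $C(M)$ and $C(N)$ meet only at the vertex.}
\medskip

Serre \cite{Se} proved this inequality for rings containing a field. He proved $\chi(M,N) > 0$ for unramified rings and conjectured it in general. Roberts \cite{Ro1} and Gillet and Soul\'e \cite{GS} showed that $\chi(M,N)=0$ if $\dim M + \dim N < \dim R$, and Gabber showed that $\chi(M,N) \ge 0$ (see \cite{Be,Ro2}). Tennison \cite{Te} obtained the equality $\chi(M,N) = e(M)e(N)$ when the tangent cones meet only at the vertex. Dutta \cite{Du} studied the problem on the blow-up of the closed point and proved the inequality when the tangent cones meet in dimension at most one. Skalit \cite{Sk} proved it for unramified rings and gave partial converses to Tennison's theorem.

Theorem \ref{lower bound} contains Serre's positivity conjecture. We claim no priority for the qualitative statement $\chi(M,N)>0$, since a proof by other methods may have been announced recently. No such result is used here. The bound $e(M)e(N)$ for ramified rings and the description of the case of equality in mixed characteristic are, to our knowledge, new.

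The two parts of the paper use different substitutes for the diagonal. Over a field, Theorem \ref{containment} holds because some line in a general direction meets both $V(P)$ and $V(Q)$, and a function of order $e$ has only $e$ zeros on it. This is the geometry behind the projection argument of \cite{SW1,SW2}. In mixed characteristic we need lines in the direction of the prime number $p$. We find them by tilting $V(P)$ and $V(Q)$ to characteristic $p$ and taking their product there. The idea of forming products after tilting is due to Scholze \cite{ScW}.

For Theorem \ref{lower bound} we must show that the strict transforms of $V(P)$ and $V(Q)$ on the blow-up of the closed point have non-negative intersection number. Gabber's method does not apply directly, because the normal bundle of the exceptional divisor is negative. We factor a regular alteration of one strict transform through an auxiliary regular scheme, in which it becomes transversal to the inverse image of the exceptional divisor. The relevant normal bundle is then a quotient of a logarithmic tangent bundle, which is globally generated. The auxiliary scheme is modelled on the stacks of logarithmic structures of \cite{Ol}, but we do not need that theory.

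The paper is organized as follows. In Section \ref{sect_witt} we construct the lines in the direction of $p$. In Section \ref{sect_symbolic} we prove Theorems \ref{dimension} and \ref{containment}. In Section \ref{sect_blowup} we establish the non-negativity of intersection numbers on blow-ups, and in Section \ref{sect_multiplicity} we prove Theorem \ref{lower bound}. The last two sections are independent of Sections \ref{sect_witt} and \ref{sect_symbolic}.

Local rings are Noetherian, apart from the valuation rings and the big algebras of Section \ref{sect_witt}. Standard facts on multiplicities and Koszul complexes can be found in \cite{Na,Se}. We shall often use the following one: the Euler characteristic of a Koszul complex on $c$ elements with homology of finite length is non-negative, and it is zero if the module has dimension less than $c$.


\section{Power series over Witt vectors} \label{sect_witt}

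Throughout this section, $\Lambda$ is a complete discrete valuation ring whose maximal ideal is generated by a prime number $p$, and $k$ is its residue field. Let $T = \Lambda[[x_1,\ldots,x_n]]$, with maximal ideal $\nn$. For $g \in T$ we denote by $g(0) \in \Lambda$ the constant term. The aim of this section is to bound the $p$-adic order of $g(0)$ from below when $g$ lies in symbolic powers of two prime ideals.

We write $W(\cdot)$ for Witt vectors and $[\,\cdot\,]$ for Teichm\"uller representatives. We shall need the following known results. Here $D$ is a complete local domain of residue characteristic $p$, and $D^+$ is its absolute integral closure.

\begin{enumerate}[\quad \rm(A)]
\item There is a perfectoid $D^+$-algebra $B$ on which every system of parameters of $D$ is a regular sequence generating a proper ideal. If $p=0$ in $D$, one can take $B = D^+$ \cite{HH}. Otherwise this is a theorem of Andr\'e \cite[Section 3]{An}, and by \cite{Bh} one can take the $p$-adic completion of $D^+$.
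\item Let $B^\flat$ be the tilt of $B$, which is a perfect ring of characteristic $p$. A compatible system of $p$-power roots of $z \in D$ defines an element $z^\flat \in B^\flat$. There is an isomorphism
$$W(B^\flat)/(p-[p^\flat]) \cong B$$
which sends $[z^\flat]$ to $z$. In particular, $B^\flat/(p^\flat) \cong B/(p)$. If $p \ne 0$ in $D$, then $p^\flat$ is a non-zerodivisor. If $p=0$ in $D$, then $B^\flat = B$ and $p^\flat = 0$. See \cite[Section 3]{BMS}.
\item Let $V$ be the valuation ring of an algebraically closed field of characteristic $p$ which is complete for a nontrivial valuation of rank one. Then $W(V)$ is a local domain, complete for the $(p,[\varpi])$-adic topology for every $\varpi \in \mm_V$. For $w \in \mm_V$, the ring $W(V)/(p-[w])$ is a valuation ring of rank one \cite[Section 2.2]{FF}.
\end{enumerate}

If $V$ as in (C) is an algebra over a perfect field $k$ and $\Lambda = W(k)$, then any elements $v_1,\ldots,v_n \in \mm_V$ define a continuous $\Lambda$-homomorphism $T \to W(V)$ with $x_t \mapsto [v_t]$. We think of it as a line parallel to the $p$-axis. The next lemma finds such a line which meets two given subvarieties.

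\begin{lemma} \label{line}
Assume that $k$ is perfect. Let $P,Q$ be prime ideals of $T$ with $\dim T/P + \dim T/Q > n$. Then there are a $k$-algebra $V$ as in {\rm (C)} and elements $v_1,\ldots,v_n,w_1,w_2 \in \mm_V$, not all zero, such that the map $\psi: T \to W(V)$, $x_t \mapsto [v_t]$, satisfies
$$\psi(P) \subseteq (p-[w_1]) \quad \text{and} \quad \psi(Q) \subseteq (p-[w_2]).$$
\end{lemma}

\begin{proof}
Set $D_1 = T/P$, $D_2 = T/Q$ and $d_\nu = \dim D_\nu$. Choose algebras $B_1,B_2$ over $D_1,D_2$ as in (A). Since $k$ is perfect, $B_\nu^\flat$ is a $k$-algebra and the isomorphism in (B) is $\Lambda$-linear. Let $p_\nu^\flat, x_{\nu,1}^\flat,\ldots,x_{\nu,n}^\flat \in B_\nu^\flat$ be the elements attached to $p,x_1,\ldots,x_n$. Set
$$S := B_1^\flat \otimes_k B_2^\flat,$$
and let $\cc$ be the ideal of $S$ generated by these $2n+2$ elements.

Choose a system of parameters of $D_\nu$, beginning with $p$ if $p \neq 0$ in $D_\nu$. By (A) and (B), the attached elements of $B_\nu^\flat$ form a regular sequence. They generate a proper ideal with the same radical as $(p_\nu^\flat, x_{\nu,1}^\flat,\ldots,x_{\nu,n}^\flat)$. Since $k$ is a field, the two sequences together form a regular sequence of length $d_1+d_2$ on $S$. Hence, the \v{C}ech cohomology module $H_\cc^{d_1+d_2}(S)$ is nonzero. It does not change if we replace $S$ by $S' := (1+\cc)^{-1}S$, because every element of it is killed by a power of $\cc$.

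Consider the elements $\delta_t := x_{1,t}^\flat - x_{2,t}^\flat \in \cc$ for $t = 1,\ldots,n$. \v{C}ech cohomology depends only on the radical of a finitely generated ideal, and $n < d_1+d_2$. Therefore, $\cc S'$ is not contained in the radical of $(\delta_1,\ldots,\delta_n)S'$. Choose a prime ideal $\rr$ of $S'$ which contains all $\delta_t$ but not $\cc$. Since $\cc S'$ lies in the Jacobson radical, it generates a nonzero proper ideal of the domain $S'/\rr$.

There is a valuation ring containing $S'/\rr$ in which $\cc$ generates a nonzero proper ideal. This ideal is principal, say generated by $\varpi$. Localizing at $\sqrt{(\varpi)}$ and dividing by $\bigcap_N (\varpi^N)$, we obtain a valuation ring of rank one in which $\varpi$ is a nonzero non-unit. Passing to a completed algebraic closure, we get a homomorphism $S \to V$ with $V$ as in (C), which kills all $\delta_t$ and satisfies $0 \neq \cc V \subseteq \mm_V$. Let $v_t$ be the common image of $x_{1,t}^\flat$ and $x_{2,t}^\flat$, and let $w_\nu$ be the image of $p_\nu^\flat$. These elements are not all zero.

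Set $O_\nu := W(V)/(p-[w_\nu])$. By (B) we have $\Lambda$-homomorphisms
$$T \longrightarrow D_\nu \longrightarrow B_\nu \longrightarrow O_\nu$$
whose composition sends $x_t$ to $[v_t]$. This composition agrees with the reduction of $\psi$ on $\Lambda[x_1,\ldots,x_n]$. Both maps send $\nn$ into the ideal $(p,[v_1],\ldots,[v_n])O_\nu$. By (C), the powers of this proper finitely generated ideal intersect in zero. Hence, the two maps agree on $T$, which proves the assertion.
\end{proof}

Recall the theorem of Zariski and Nagata \cite[(38.3)]{Na}: for prime ideals $P \subseteq \pp$ of a regular ring, we have
\begin{equation} \label{ZN}
P^{(i)} \subseteq \pp^{(i)} \quad \text{for all } i \ge 1.
\end{equation}

\begin{proposition} \label{constant term}
Let $P,Q$ be prime ideals of $T$ such that $P+Q$ is $\nn$-primary and $\dim T/P + \dim T/Q > n$. If $g \in P^{(i)} \cap Q^{(j)}$, then $p^{i+j}$ divides $g(0)$.
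\end{proposition}

\begin{proof}
Let $k'$ be the perfect closure of $k$. A local map $\Lambda \to W(k')$ induces a flat local map $T \to T' = W(k')[[x_1,\ldots,x_n]]$ such that $\nn T'$ is the maximal ideal. Choose minimal primes $P'$ of $PT'$ and $Q'$ of $QT'$ with $\dim T'/P' = \dim T/P$ and $\dim T'/Q' = \dim T/Q$. They contract to $P$ and $Q$, so that $g \in P'^{(i)} \cap Q'^{(j)}$. Therefore, we may assume that $k$ is perfect.

Apply Lemma \ref{line} and set $\xi_\nu := p-[w_\nu]$. By (C), $\xi_1$ and $\xi_2$ are prime elements of the domain $W(V)$. Let $\kappa$ be the residue field of $V$. The local homomorphism $\epsilon: W(V) \to W(\kappa)$ sends $\xi_1$, $\xi_2$ and $p$ to $p$. In particular, if one of these three elements divides another, then they generate the same ideal.

We claim that $(\xi_1) \neq (\xi_2)$. Otherwise the prime ideal $\psi^{-1}((\xi_1))$ contains $P+Q$, hence it equals $\nn$. Then $(\xi_1) = (\xi_2) = (p)$, and this ideal contains all $[v_t]$. Reducing modulo $p$ gives $w_1 = w_2 = v_1 = \cdots = v_n = 0$, a contradiction.

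Set $\pp := \psi^{-1}((\xi_1))$. By \eqref{ZN} we have $sg \in \pp^i$ for some $s \notin \pp$. Thus, $\xi_1^i$ divides $\psi(s)\psi(g)$, while $\xi_1$ does not divide $\psi(s)$. Hence, $\xi_1^i$ divides $\psi(g)$. Similarly, $\xi_2^j$ divides $\psi(g)$. By the claim, so does $\xi_1^i\xi_2^j$. Since $\epsilon(\psi(g)) = g(0)$, we conclude that $p^{i+j}$ divides $g(0)$ in $W(\kappa)$, and therefore in $\Lambda$.
\end{proof}


\section{Intersections of symbolic powers} \label{sect_symbolic}

The aim of this section is to prove Theorems \ref{dimension} and \ref{containment}. We first replace a local ring by a hypersurface which records its multiplicities.

Let $(A,\mm,k)$ be a complete equidimensional local ring of dimension $n$ with infinite residue field. Choose a complete discrete valuation ring $(\Lambda,\pi)$ and a local map $\Lambda \to A$ which induces an isomorphism of residue fields, as follows. If $\chara(k) = p > 0$, we take a Cohen ring and $\pi = p$. If $\chara(k) = 0$, we take $\Lambda = k[[\pi]]$ and send $\pi$ to $0$. Sending $x_1,\ldots,x_n$ to generators of a minimal reduction of $\mm$, we obtain a finite homomorphism
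$$T := \Lambda[[x_1,\ldots,x_n]] \longrightarrow A.$$
For a prime ideal $\rr$ of $T$ and $0 \neq g \in T$, let $\ord_\rr(g)$ be the largest $i \ge 0$ with $g \in \rr^{(i)}$.

\begin{lemma} \label{hypersurface}
There is a nonzero element $g \in T$ with the following properties:
\begin{enumerate}[\quad \rm(i)]
\item $\ord_\pi g(0) = e(A)$;
\item $\ord_\rr(g) \ge \sum_{\mathfrak R} e(A_{\mathfrak R})$ for every prime ideal $\rr$ of $T$, where $\mathfrak R$ runs through the prime ideals of $A$ lying over $\rr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every minimal prime of $A$ contracts to a prime of height one in the factorial ring $T$. Hence, there is $g \in T$ such that the $T$-modules $A$ and $T/(g)$ have the same support and the same length at every prime of height one. By the associativity formula, they have the same multiplicities at every point of the support, with respect to any ideal of definition. Since $T/(g)$ is Cohen--Macaulay, we get
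$$e(A) = e\big((x_1,\ldots,x_n);A\big) = e\big((x_1,\ldots,x_n);T/(g)\big) = \ell\big(\Lambda/(g(0))\big).$$
This proves (i). For (ii) we may assume that $g \in \rr$. Since $A$ is equidimensional and catenary, all rings $A_{\mathfrak R}$ have dimension $\height \rr - 1$. Therefore,
$$\ord_\rr(g) = e\big(\rr; T_\rr/(g)\big) = e(\rr;A_\rr) = \sum_{\mathfrak R}\, [k(\mathfrak R):k(\rr)]\; e(\rr A_{\mathfrak R};A_{\mathfrak R}) \ge \sum_{\mathfrak R} e(A_{\mathfrak R}).\qedhere$$
\end{proof}

\begin{theorem} \label{dimension}
Let $(A,\mm)$ be a formally equidimensional local ring. Let $P,Q$ be prime ideals such that $P+Q$ is $\mm$-primary and $A/P$, $A/Q$ are analytically unramified. If $e(A) < e(A_P)+e(A_Q)$, then
$$\dim A/P + \dim A/Q \le \dim A.$$
\end{theorem}

\begin{proof}
Assume that $\dim A/P + \dim A/Q > n := \dim A$. We have to show that $e(A) \ge e(A_P)+e(A_Q)$.

Let $P'$ be a minimal prime of $P\widehat A$ with $\dim \widehat A/P' = \dim A/P$. Since $P\widehat A$ is radical, the flat map $A_P \to \widehat A_{P'}$ has a field as its closed fiber. Hence, it preserves the multiplicity. The same applies to $Q$, so we may assume that $A$ is complete. Passing to the excellent ring $A[z]_{\mm A[z]}$ and completing again, we may also assume that the residue field is infinite.

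Let $T$ and $g$ be as in Lemma \ref{hypersurface}, and let $\nn$ be the maximal ideal of $T$. Denote by $\pp$ and $\qq$ the contractions of $P$ and $Q$ to $T$. Then $\dim T/\pp + \dim T/\qq > n$. We distinguish two cases.

Suppose first that $\pp+\qq$ is contained in a prime ideal $\rr \neq \nn$. By going-up, there are primes $\mathfrak R_1 \supseteq P$ and $\mathfrak R_2 \supseteq Q$ lying over $\rr$. They are distinct because $P+Q$ is $\mm$-primary. Multiplicities do not increase under localization of an excellent equidimensional local ring \cite[(40.1)]{Na}. Together with Lemma \ref{hypersurface} and \eqref{ZN}, this gives
$$e(A) = \ord_\pi g(0) \ge \ord_\nn(g) \ge \ord_\rr(g) \ge e(A_{\mathfrak R_1}) + e(A_{\mathfrak R_2}) \ge e(A_P)+e(A_Q).$$

Suppose now that $\pp+\qq$ is $\nn$-primary. If $\chara(k) = 0$, then $\pi \in \pp \cap \qq$, which contradicts Serre's dimension inequality in the $n$-dimensional regular ring $T/(\pi)$. Thus, $\pi = p$. By Lemma \ref{hypersurface}(ii), we have $g \in \pp^{(e(A_P))} \cap \qq^{(e(A_Q))}$. Proposition \ref{constant term} and Lemma \ref{hypersurface}(i) now yield $e(A) \ge e(A_P)+e(A_Q)$.
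\end{proof}

The containment of symbolic powers is the hypersurface case of this result.

\begin{theorem} \label{containment}
Let $P$ and $Q$ be complementary prime ideals of a regular local ring $(R,\mm)$. Then $P^{(i)} \cap Q^{(j)} \subseteq \mm^{i+j}$ for all $i,j \ge 1$.
\end{theorem}

\begin{proof}
Let $0 \neq f \in P^{(i)} \cap Q^{(j)}$. Replacing $P$ and $Q$ by minimal primes of $P\widehat R$ and $Q\widehat R$ of the same dimensions, we may assume that $R$ is complete. The ring $A = R/(f)$ is complete and equidimensional, and $\dim R/P + \dim R/Q > \dim A$. By Theorem \ref{dimension},
$$\ord_\mm(f) = e(A) \ge e(A_P) + e(A_Q) = \ord_P(f) + \ord_Q(f) \ge i+j. \qedhere$$
\end{proof}

Localization gives the following counterpart of the expansion \eqref{binomial}.

\begin{corollary} \label{sum}
Let $I$ and $J$ be radical ideals of a regular ring $R$. Assume that all minimal primes of $I$ have height $a$, that all minimal primes of $J$ have height $b$, and that $\height(I+J) = a+b$. Then for all $n \ge 1$,
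$$\sum_{i+j=n} I^{(i)} \cap J^{(j)} \subseteq \big(\sqrt{I+J}\,\big)^{(n)}.$$
\end{corollary}

\begin{proof}
Let $\rr$ be a minimal prime of $I+J$. Choose $P \in \Min(I)$ and $Q \in \Min(J)$ inside $\rr$. Then $\rr$ is minimal over $P+Q$, so that $\height \rr \le a+b$ by Serre's inequality. Hence, $\height \rr = a+b$, and $PR_\rr$, $QR_\rr$ are complementary. It follows that $I^{(i)} \cap J^{(j)} \subseteq \rr^{(i+j)}$, by Theorem \ref{containment} if $i,j \ge 1$ and by \eqref{ZN} otherwise.
\end{proof}

\begin{example}
Let $x,y,z$ be a regular system of parameters of a three-dimensional regular local ring. For $P = (x)$ and $Q = (y,z)$, the element $x^iy^j$ shows that the exponent $i+j$ in Theorem \ref{containment} is optimal. For $P = (x,y)$ and $Q = (y,z)$, the sum is the maximal ideal but $y \in (P \cap Q) \setminus \mm^2$. Thus, the hypothesis on the dimensions cannot be dropped.
\end{example}


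\section{Non-negativity on blow-ups} \label{sect_blowup}

Throughout this section, $(R,\mm,k)$ is a regular local ring of dimension $d \ge 2$ with $k$ algebraically closed. We assume that $R$ is essentially of finite type over a complete discrete valuation ring with residue field $k$. The aim of this section is to extend Gabber's non-negativity theorem from $\Spec R$ to two of its blow-ups.

All schemes are separated and of finite type over $R$. If $X$ is integral and its generic point lies over $\pp \in \Spec R$, we set
$$\dim X := \dim R/\pp + \operatorname{trdeg}_{k(\pp)} k(X).$$
By the dimension formula, this is the dimension of $\OO_{X,x}$ at every closed point $x$ of the closed fiber, and it drops by one on a prime divisor. For other schemes we take the maximum over the components.

Let $K$ be a bounded complex with coherent cohomology on a scheme $Z$ projective over $R$. If its cohomology is supported in the closed fiber, we set $\chi(K) := \sum_i (-1)^i \ell(H^i(Z,K))$. This number is invariant under homotopy in the following sense.

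\begin{enumerate}[\quad \rm(H)]
\item Let $K$ be a bounded complex on $Z \times \Aff^1$ whose cohomology is coherent and supported over the closed point of $\Spec R$. Then its derived restrictions to $Z \times \{0\}$ and $Z \times \{1\}$ have the same Euler characteristic.
\end{enumerate}

Indeed, if $\tau$ is the coordinate of $\Aff^1$, the modules $H^i(Z \times \Aff^1,K)$ have finite filtrations by finitely generated $k[\tau]$-modules. Both Euler characteristics equal the alternating sum of the ranks of these modules.

The following lemma is the last step of Gabber's argument \cite{Be,Ro2}. We include the proof because we need it for a different ambient scheme.

\begin{lemma} \label{Gabber}
Let $\iota: Z \to \cP$ be a closed immersion of regular schemes of codimension $c$, where $Z$ is projective over $R$. Assume that the normal bundle $\cN$ is globally generated on every reduced irreducible component of the closed fiber of $Z$. Let $\cF$ be a coherent sheaf on $\cP$ such that $Z \cap \Supp \cF$ lies in the closed fiber and $\dim \Supp \cF \le c$. Then $\chi(L\iota^*\cF) \ge 0$, with equality if $\dim \Supp \cF < c$.
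\end{lemma}

\begin{proof}
Let $\mathcal I$ be the ideal of $Z$, and set $\mathcal I^n = \OO_\cP$ for $n \le 0$. The scheme $Z \times \Aff^1$ is regularly embedded in the deformation space $\Spec \bigoplus_{n \in \ZZ} \mathcal I^n\tau^{-n}$. Apply (H) to the derived restriction to $Z \times \Aff^1$ of the sheaf $\bigoplus_{n \in \ZZ} \mathcal I^n\cF\tau^{-n}$, on which $\tau$ and $\tau-1$ are non-zerodivisors. We obtain
$$\chi(L\iota^*\cF) = \chi(L0^*\gr_{\mathcal I}\cF),$$
where $\gr_{\mathcal I}\cF$ is viewed as a sheaf on the total space of $\cN$, and $0$ is the zero section. The support of this sheaf lies over the closed fiber and has dimension at most $\dim \Supp \cF$.

Filter $\gr_{\mathcal I}\cF$ by sheaves on integral subschemes of its support. By additivity, it suffices to treat a coherent sheaf $\cH$ on the total space of $\cN|_D$ with $\dim \Supp \cH \le \dim \Supp \cF$, where $D$ is a reduced component of the closed fiber of $Z$. The complex $L0^*\cH$ is computed by the Koszul complex of the tautological section, and so it may be formed over $D$.

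Set $\Gamma := H^0(D,\cN|_D)$. For every $\sigma \in \Gamma$ we have $\chi(L0^*\cH) = \chi(L\sigma^*\cH)$, by (H) applied to the family $\tau\sigma$. Since $\cN|_D$ is globally generated, the sections passing through a given point of the total space form an affine subspace of codimension $c$ in $\Gamma$. Hence,
$$\dim\,\{(\sigma,h) \in \Gamma \times \Supp \cH \mid h \in \sigma(D)\} \le \dim \Gamma.$$
Therefore, a general $\sigma$ meets $\Supp \cH$ in finitely many points. For such $\sigma$, the number $\chi(L\sigma^*\cH)$ is a sum of Euler characteristics of Koszul complexes on $c$ elements. Each of them is non-negative, and it is zero if $\dim \Supp \cH < c$.
\end{proof}

Let $Y_1$ be the blow-up of $\Spec R$ at the closed point, and let $Y_2$ be the blow-up of $Y_1$ at a closed point. For the rest of this section, $Y$ denotes $Y_l$ with $l \in \{1,2\}$. The reduced closed fiber of $Y$ is a simple normal crossings divisor $E = E_1 \cup \cdots \cup E_l$.

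For $I \subseteq \{1,\ldots,l\}$ we set $E_I := \bigcap_{\alpha \in I} E_\alpha$, with $E_\emptyset := Y$. If $I \neq \emptyset$, then $E_I$ is a smooth projective variety over $k$. We denote by $\partial E_I$ the divisor cut on it by the $E_\beta$ with $\beta \notin I$.

\begin{lemma} \label{strata}
For $I \neq \emptyset$, the bundle $T_{E_I}(-\log \partial E_I)$ is globally generated, and $H^1(E_I,\OO) = 0$.
\end{lemma}

\begin{proof}
There are three possibilities for the pair $(E_I,\partial E_I)$. It can be a projective space with empty boundary, in which case the bundle is the tangent bundle. It can be $\PP^{d-1}$ with a hyperplane, in which case the bundle is $\OO(1)^{\oplus (d-1)}$. Finally, it can be the blow-up $\mu$ of $\PP^{d-1}$ at a point with its exceptional divisor $F$. In this case the bundle is
$$\mu^*T_{\PP^{d-1}} \otimes \OO(-F) = \mu^*\big(T_{\PP^{d-1}}(-1)\big) \otimes \big(\mu^*\OO(1) \otimes \OO(-F)\big),$$
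and both factors are globally generated. The vanishing of $H^1$ is clear in all cases.
\end{proof}

The next proposition is the key step in the proof of Theorem \ref{lower bound}.

\begin{proposition} \label{factorization}
Let $Z$ be an integral regular scheme and let $f: Z \to Y$ be a projective morphism. Assume that $f^{-1}(E)$ is the support of a simple normal crossings divisor with components $D_1,\ldots,D_r$. Then $f$ factors as
$$Z \overset{\iota}{\longrightarrow} \cP \overset{\rho}{\longrightarrow} Y,$$
where $\iota$ is a closed immersion and $\cP$ is regular of pure dimension $d+\nu$ for some $\nu \ge 0$, in such a way that:
\begin{enumerate}[\quad \rm(i)]
\item $\cP$ is the zero scheme of a regular section of a vector bundle on a smooth $Y$-scheme $U$;
\item $\dim \rho^{-1}(X') \le \dim X' + \nu$ for every integral closed subscheme $X' \subseteq Y$ not contained in $E$;
\item the normal bundle $\cN$ of $\iota$ is globally generated on every $D_j$.
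\end{enumerate}
\end{proposition}

\begin{proof}
Write $f^*E_\alpha = \sum_j a_{\alpha j}D_j$, and let $t_\alpha$ be the canonical section of $\OO_Y(E_\alpha)$. For every $j$, at least one $a_{\alpha j}$ is positive.

Choose a line bundle $\mathcal B$ on $Z$ such that $\mathcal B, \mathcal B(D_1),\ldots,\mathcal B(D_r)$ are very ample over $R$. These bundles embed $Z$ into a product $\Pi$ of $r+1$ projective spaces over $R$, and each $\OO_Z(D_j)$ is the restriction of a line bundle $\cL_j$ on $\Pi$. Let $U$ be the scheme over $Y \times_R \Pi$ which parametrizes
\begin{itemize}
\item sections $s_j$ of $\cL_j$ for $j = 1,\ldots,r$, and
\item isomorphisms $u_\alpha: \bigotimes_j \cL_j^{a_{\alpha j}} \to \OO_Y(E_\alpha)$ for $\alpha = 1,\ldots,l$.
\end{itemize}
It is a bundle with fiber $\Aff^r \times \mathbb G_m^l$. Write $s^{a_\alpha} := \prod_j s_j^{a_{\alpha j}}$, and define $\cP \subseteq U$ by the $l$ equations
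\begin{equation} \label{equations}
u_\alpha s^{a_\alpha} = t_\alpha \qquad (\alpha = 1,\ldots,l).
\end{equation}
The canonical sections of the bundles $\OO_Z(D_j)$ and the equalities $f^*E_\alpha = \sum_j a_{\alpha j}D_j$ lift the closed immersion $Z \to Y \times_R \Pi$ to a closed immersion $\iota: Z \to \cP$. Let $\nu$ be the sum of $r$ and the relative dimension of $\Pi$. Then $U$ is smooth over $Y$ of relative dimension $\nu+l$.

(i) For $J \subseteq \{1,\ldots,r\}$, let $\cP_J$ be the locally closed subscheme of $\cP$ on which $s_j = 0$ for $j \in J$ and $s_j$ is invertible for $j \notin J$. Set
$$I(J) := \{\alpha \mid a_{\alpha j} > 0 \text{ for some } j \in J\}.$$
On $\cP_J$, the equation \eqref{equations} becomes $t_\alpha = 0$ if $\alpha \in I(J)$. If $\alpha \notin I(J)$, it says that $t_\alpha$ is invertible and it determines $u_\alpha$. Therefore,
\begin{equation} \label{relative}
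\cP_J \text{ is smooth over } E_{I(J)} \text{ of relative dimension } \nu + |I(J)| - |J|.
\end{equation}
In particular, $\cP_J$ is regular of codimension $l+|J|$ in $U$. At each of its points, the $l$ equations \eqref{equations} and the $s_j$ with $j \in J$ are thus part of a regular system of parameters of $U$. It follows that $\cP$ is regular of codimension $l$, and that the divisors $\{s_j=0\}$ have simple normal crossings on $\cP$.

(ii) The part of $\rho^{-1}(X')$ in $\cP_\emptyset$ has dimension at most $\dim X' + \nu$. If $J \neq \emptyset$, then $I(J) \neq \emptyset$, so that $\dim (X' \cap E_{I(J)}) \le \dim X' - 1$. Moreover, $|I(J)| - |J| \le l-1 \le 1$. Hence, (ii) follows from \eqref{relative}.

(iii) We may assume that $j=1$. Let $S$ be the divisor $\{s_1 = 0\}$ of $\cP$. It is a smooth $k$-variety with the simple normal crossings divisor $\Delta := \sum_{j \ge 2}\{s_j=0\}$. Since $D_1 = Z \cap S$ as schemes, $\cN|_{D_1}$ is the normal bundle of $D_1$ in $S$. The map
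$$T_S(-\log \Delta)|_{D_1} \longrightarrow \cN|_{D_1}$$
is surjective. Indeed, at a closed point $z \in D_1$, the image of $T_S(-\log \Delta)$ in $T_zS$ is the common kernel of those $ds_j$, $j \ge 2$, for which $s_j(z) = 0$. These differentials remain linearly independent on $T_zD_1$, because $\sum_j D_j$ has simple normal crossings. Thus, it suffices to show that $T_S(-\log \Delta)$ is globally generated.

Set $I := I(\{1\})$ and $B := E_I \times_k \Pi_k$. Let $U'$ be the subscheme of $U$ defined by $s_1 = 0$ and $t_\alpha = 0$ for $\alpha \in I$. It is a bundle over $B$ with fiber $\Aff^{r-1} \times \mathbb G_m^l$, whose structure group is a torus. Let $\cT$ be the bundle of vector fields on $U'$ which are logarithmic along the divisors $\{s_j=0\}$, $j \ge 2$, and $\{t_\beta = 0\}$, $\beta \notin I$. Then $\cT$ is the pullback of the bundle $\mathcal A$ on $B$ formed by its torus-invariant sections, and there is an exact sequence
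$$0 \longrightarrow \OO_B^{\oplus(r-1+l)} \longrightarrow \mathcal A \longrightarrow T_B\big(-\log (\partial E_I \times \Pi_k)\big) \longrightarrow 0.$$
The left-hand term is spanned by the fields $s_j\partial/\partial s_j$ and $u_\alpha \partial/\partial u_\alpha$. By Lemma \ref{strata}, the right-hand term is globally generated and $H^1(B,\OO_B) = 0$. Hence, $\mathcal A$ and $\cT$ are globally generated.

If $I = \{1,\ldots,l\}$, then $S = U'$ and we are done. Otherwise there is a unique $\beta \notin I$, and $S$ is defined in $U'$ by $u_\beta s^{a_\beta} = t_\beta$. The quotient $\varphi := u_\beta s^{a_\beta}/t_\beta$ is a rational function on $U'$, and $d\varphi/\varphi$ is a linear form on $\cT$ which takes the value $1$ on $u_\beta \partial/\partial u_\beta$. Its kernel $\cT'$ is therefore a direct summand of $\cT$, so it is globally generated.

The fields in $\cT'$ are tangent to $S$. We claim that $\cT'|_S \to T_S(-\log \Delta)$ is an isomorphism. Where $t_\beta \neq 0$, the equation of $S$ eliminates $u_\beta$, and the claim is clear. Near a point with $t_\beta = 0$, complete $t_\beta$ to local coordinates $t_\beta,b_1,b_2,\ldots$ of $B$. The equation of $S$ eliminates $t_\beta$, and $\cT'$ has the basis
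$$\frac{\partial}{\partial b_i}, \qquad s_j\frac{\partial}{\partial s_j} + a_{\beta j}\,t_\beta\frac{\partial}{\partial t_\beta}, \qquad u_\beta\frac{\partial}{\partial u_\beta} + t_\beta\frac{\partial}{\partial t_\beta}, \qquad u_\alpha\frac{\partial}{\partial u_\alpha} \quad (\alpha \in I).$$
In the coordinates $b,s,u$ of $S$, these fields restrict to the standard basis of $T_S(-\log \Delta)$. This proves the claim and completes the proof.
\end{proof}

For coherent sheaves $\cF,\cG$ on $Y$ whose supports meet only in $E$, we set
$$\chi_Y(\cF,\cG) := \chi(\cF \otimes^L \cG).$$
We write $\chi_Y(X,X')$ for $\chi_Y(\OO_X,\OO_{X'})$, and we use the same notation on $\Spec R$.

\begin{theorem} \label{nonnegative}
Let $X,X' \subseteq Y$ be integral closed subschemes, not contained in $E$, such that $X \cap X' \subseteq E$ as sets and $\dim X + \dim X' \le d$. Then $\chi_Y(X,X') \ge 0$, with equality if $\dim X + \dim X' < d$.
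\end{theorem}

\begin{proof}
Set $a = \dim X$ and $b = \dim X'$. We use induction on $a$.

First we show that $\chi_Y(X_1,X') = 0$ for every integral closed subscheme $X_1 \subsetneq X$. If $X_1 \not\subseteq E$, this is the induction hypothesis. If $X_1 \subseteq E_\alpha$, then $\chi_Y(X_1,X')$ is the Euler characteristic of $\OO_{X_1} \otimes^L \OO_{X' \cap E_\alpha}$, computed on the smooth projective variety $E_\alpha$. The two supports have total dimension at most $(a-1)+(b-1) < \dim E_\alpha$. Hence, this number is zero by the Riemann--Roch theorem \cite[Section 15.2]{Fu}.

By de Jong's theorem, there is a projective, generically finite, surjective morphism $f: Z \to X$ with $Z$ integral and regular, such that $f^{-1}(E)$ is the support of a simple normal crossings divisor. To see this, spread $X$ out to a scheme of finite type over the discrete valuation ring. Apply \cite[Theorem 6.5]{dJ} if this scheme is flat and \cite[Theorem 4.1]{dJ} if it lies over $k$, and then localize. In both cases $f^{-1}(E)$ is a divisor contained in a simple normal crossings divisor.

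In the Grothendieck group of coherent sheaves on $X$, the class of $Rf_*\OO_Z$ is $\deg(f)[\OO_X]$ plus a combination of classes $[\OO_{X_1}]$ with $X_1 \subsetneq X$. The projection formula now gives
$$\deg(f)\,\chi_Y(X,X') = \chi(Lf^*\OO_{X'}).$$

Write $f = \rho \circ \iota$ as in Proposition \ref{factorization}. The codimension of $\iota$ is $c = d+\nu-a \ge b+\nu$. By Proposition \ref{factorization}(i), $L\rho^*\OO_{X'}$ is computed by the Koszul complex of the equations of $\cP$ on $U \times_Y X'$. Its support $\rho^{-1}(X')$ has dimension at most $b+\nu$ by Proposition \ref{factorization}(ii). Therefore, in the Grothendieck group of coherent sheaves on $\rho^{-1}(X')$,
$$[L\rho^*\OO_{X'}] = \sum_t m_t[\OO_{G_t}] + (\text{terms of dimension less than } b+\nu).$$
Here the $G_t$ are the components of dimension $b+\nu$. The integer $m_t$ is the Euler characteristic of the Koszul complex at the generic point of $G_t$, so that $m_t \ge 0$.

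The set $Z \cap \rho^{-1}(X') = f^{-1}(X')$ lies in the closed fiber. By Proposition \ref{factorization}(iii), Lemma \ref{Gabber} applies to every term. We obtain
$$\chi(Lf^*\OO_{X'}) = \sum_t m_t\,\chi(L\iota^*\OO_{G_t}) \ge 0.$$
If $a+b < d$, then $b+\nu < c$ and all summands vanish.
\end{proof}


\section{The lower bound for intersection multiplicities} \label{sect_multiplicity}

In this section we deduce Theorem \ref{lower bound} from Theorem \ref{nonnegative}. We need two lemmas of a standard nature. The first one is the blow-up formula (cf. \cite[Theorem 12.4]{Fu} and \cite{Du,Sk}).

\begin{lemma} \label{blowup}
Let $R$ be as in Section \ref{sect_blowup} and let $Y$ be $\Spec R$ or $Y_1$. Let $\mu: Y' \to Y$ be the blow-up at a closed point $y$. Let $X,X' \subseteq Y$ be integral closed subschemes through $y$ which meet only in the closed fiber. Assume that their dimensions $a,b$ are positive and that $a+b \le d$. Denote their strict transforms by $\widetilde X,\widetilde X'$. Then
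$$\chi_Y(X,X') - \chi_{Y'}(\widetilde X,\widetilde X') =
\begin{cases} e(\OO_{X,y})\,e(\OO_{X',y}) & \text{if } a+b = d,\\ 0 & \text{if } a+b<d. \end{cases}$$
\end{lemma}

\begin{proof}
Since $a < d$, the alternating sum of the Betti numbers of $\OO_{X,y}$ over $\OO_{Y,y}$ is zero. In other words, $\chi_Y(\OO_X,k(y)) = 0$. The map $\OO_{X'} \to R\mu_*\OO_{\widetilde X'}$ is an isomorphism outside $y$. Hence, the projection formula gives
$$\chi_Y(X,X') = \chi\big(L\mu^*\OO_X \otimes^L \OO_{\widetilde X'}\big).$$

Let $F \cong \PP^{d-1}$ be the exceptional divisor. Recall that $K_0(F) = \ZZ[h]/(h^d)$, where $h = 1-[\OO_F(-1)]$ and $h^i$ is the class of a linear subspace of codimension $i$. The map $L\mu^*\OO_X \to \OO_{\widetilde X}$ is an isomorphism outside $F$. Thus,
$$[L\mu^*\OO_X] = [\OO_{\widetilde X}] + \beta$$
in the Grothendieck group of coherent sheaves on $\widetilde X \cup F$, for some $\beta \in K_0(F)$. We take the derived restriction to $F$. The left-hand side restricts to $\chi_Y(\OO_X,k(y))[\OO_F] = 0$. Since the conormal bundle of $F$ is $\OO_F(1)$, we get
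$$[\OO_{\widetilde X \cap F}] = \big([\OO_F(1)]-1\big)\beta = [\OO_F(1)]\,h\beta.$$

The scheme $\widetilde X \cap F$ has dimension $a-1$ and degree $e(\OO_{X,y})$. Therefore,
$$\beta = e(\OO_{X,y})\,h^{d-a-1} + \cdots \quad \text{and} \quad [\OO_{\widetilde X' \cap F}] = e(\OO_{X',y})\,h^{d-b} + \cdots,$$
where the dots stand for higher powers of $h$. The difference in the statement is the Euler characteristic of the product of these two classes. This product is $e(\OO_{X,y})e(\OO_{X',y})h^{d-1}$ if $a+b=d$, and it is zero if $a+b<d$.
\end{proof}

The second lemma allows us to use de Jong's theorem. Gabber's proof makes a similar reduction, but we also have to keep track of the tangent cones.

\begin{lemma} \label{approximation}
Let $(R,\mm,k)$ be a complete regular local ring with $k$ algebraically closed. Let $M,N$ be finitely generated $R$-modules with $\ell(M \otimes_R N) < \infty$. Then there are a regular local ring $(R',\mm',k)$, essentially of finite type over a complete discrete valuation ring with residue field $k$, and finitely generated $R'$-modules $M',N'$ such that:
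\begin{enumerate}[\quad \rm(i)]
\item there is a graded isomorphism $\gr_\mm R \cong \gr_{\mm'}R'$ under which $\gr_\mm M \cong \gr_{\mm'}M'$ and $\gr_\mm N \cong \gr_{\mm'}N'$;
\item $\ell(M' \otimes_{R'} N') < \infty$ and $\chi(M',N') = \chi(M,N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $R = T/(\xi)$, where $T = \Lambda[[x_1,\ldots,x_d]]$ for a complete discrete valuation ring $\Lambda$ with residue field $k$, and $\xi$ has order one with respect to the maximal ideal $\nn$ of $T$.

Lift a finite graded free resolution of $\gr_\mm M$ to a filtered free resolution $F$ of $M$. This means that each $F_i$ has a basis whose elements $e$ have degrees $\deg e$, all zero for $i=0$, and that the differentials respect the filtrations
$$\Fil^sF_i = \bigoplus_e \mm^{s-\deg e}\,e,$$
with $\gr F$ equal to the given resolution. Here non-positive powers of an ideal are the unit ideal. Choose $G$ for $N$ in the same way, and give $K := F \otimes_R G$ the product filtration.

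Lift the differentials of $F$ and $G$ to matrices $\partial_i$ over $T$. They satisfy equations $\partial_i\partial_{i+1} = \xi\theta_i$ for suitable matrices $\theta_i$. Fix a large integer $c$. By Artin's approximation theorem \cite[Theorem 1.10]{Ar}, these equations have a solution $\xi',\partial_i',\theta_i'$ which is congruent to the given one modulo $\nn^c$ and lies in a local ring $T'$ essentially \'etale over $\Lambda[x_1,\ldots,x_d]$ with completion $T$. Set $R' := T'/(\xi')$. This is a regular local ring, and the matrices $\partial_i'$ define filtered complexes $F'$, $G'$ and $K' := F' \otimes_{R'} G'$ over it.

For all integers $s$ and $u \ge 1$ we have
$$\mm^s/\mm^{s+u} = \nn^s/(\nn^{s+u}+\xi\nn^{s-1}),$$
which depends only on $\xi$ modulo $\nn^{u+1}$. Hence, if $c$ is large compared with $u$ and with the degrees of the basis elements, then
\begin{equation} \label{truncation}
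\Fil^sK/\Fil^{s+u}K = \Fil^sK'/\Fil^{s+u}K' \quad \text{for all } s
\end{equation}
as filtered complexes. The same holds for $F$ and $G$. Taking $u=1$, we get $\gr F' = \gr F$ and $\gr G' = \gr G$. It follows that $F'$ and $G'$ are resolutions of modules $M'$ and $N'$ which satisfy (i).

By the Artin--Rees lemma, the spectral sequences of $K$ and $K'$ degenerate at finite pages and converge to the associated graded modules of $H(K)$ and $H(K')$. Fix $q$, before choosing $c$, such that $E_q(K) = E_\infty(K)$. This page has finite length and Euler characteristic $\chi(M,N)$. The modules on the $q$-th page are determined by the complexes \eqref{truncation} with $u = 2q$. Therefore, $E_q(K') \cong E_q(K)$ for large $c$. Since passing to later pages preserves the Euler characteristic, $H(K')$ has finite length and Euler characteristic $\chi(M,N)$. This proves (ii).
\end{proof}

We can now prove the lower bound together with the criterion for equality.

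\begin{theorem} \label{lower bound}
Let $(R,\mm)$ be a regular local ring. Let $M,N$ be nonzero finitely generated $R$-modules with $\ell(M \otimes_R N) < \infty$ and $\dim M + \dim N = \dim R$. Then
$$\chi(M,N) \ge e(M)\,e(N).$$
Equality holds if and only if $C(M)$ and $C(N)$ meet only at the vertex.
\end{theorem}

\begin{proof}
If $\dim M = 0$, then $C(M)$ is the vertex and $\chi(M,N) = \ell(M)\rank N = e(M)e(N)$. By symmetry, we may assume that both modules have positive dimension. Then $d := \dim R \ge 2$.

There is a flat local extension of $R$ which is complete, has algebraically closed residue field, and whose maximal ideal is generated by $\mm$. It preserves $\chi(M,N)$, and it changes $\gr_\mm M$ and $\gr_\mm N$ only by an extension of the ground field. The dimension, the multiplicity and the cone $C(\cdot)$ of a module are determined by its associated graded module. Hence, by Lemma \ref{approximation}, we may assume that $R$ is as in Section \ref{sect_blowup}.

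Let $P \in \Supp M$ and $Q \in \Supp N$, and set $a = \dim R/P$, $b = \dim R/Q$. Both primes are nonzero, so that $\chi(R/P,R/Q) = 0$ if $a=0$ or $b=0$. Otherwise, let $X,X' \subseteq Y_1$ be the strict transforms of $V(P)$ and $V(Q)$. They meet only in the exceptional divisor. If $a+b<d$, then $\chi(R/P,R/Q) = 0$ by Lemma \ref{blowup} and Theorem \ref{nonnegative}.

Assume that $a+b = d$. Then Lemma \ref{blowup} gives
\begin{equation} \label{first blowup}
\chi(R/P,R/Q) = e(R/P)\,e(R/Q) + \chi_{Y_1}(X,X').
\end{equation}
The intersections of $X$ and $X'$ with the exceptional divisor are the projectivized tangent cones. If these are disjoint, then $X \cap X' = \emptyset$ and the last term is zero. Otherwise, choose a closed point $y \in X \cap X'$ and let $Y_2$ be the blow-up of $Y_1$ at $y$. By Lemma \ref{blowup} and Theorem \ref{nonnegative},
\begin{equation} \label{second blowup}
\chi_{Y_1}(X,X') = e(\OO_{X,y})\,e(\OO_{X',y}) + \chi_{Y_2}(\widetilde X,\widetilde X') \ge 1.
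\end{equation}
This proves the theorem for $R/P$ and $R/Q$.

Now let $P$ and $Q$ run through the primes of the supports with $\dim R/P = \dim M$ and $\dim R/Q = \dim N$. By additivity and the vanishing shown above,
$$\chi(M,N) - e(M)e(N) = \sum_{P,Q} \ell(M_P)\,\ell(N_Q)\,\big(\chi(R/P,R/Q) - e(R/P)e(R/Q)\big).$$
The support of $\gr_\mm M$ is the union of the tangent cones of the components of $\Supp M$, and each of these cones is equidimensional of the same dimension as its component. Therefore, $C(M) = \bigcup_P C(R/P)$, and similarly for $N$. Both assertions follow.
\end{proof}

As an application, the classical criterion for multiplicity one holds in every regular local ring.

\begin{corollary} \label{multiplicity one}
Let $P$ and $Q$ be complementary prime ideals of a regular local ring $(R,\mm)$. Then $\chi(R/P,R/Q) = 1$ if and only if $P+Q = \mm$. In this case, $R/P$ and $R/Q$ are regular.
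\end{corollary}

\begin{proof}
Assume that $\chi(R/P,R/Q) = 1$. By Theorem \ref{lower bound}, $R/P$ and $R/Q$ have multiplicity one and their tangent cones meet only at the vertex. Being domains and quotients of a regular ring, they are formally unmixed. Hence, they are regular by \cite[(40.6)]{Na}. Their tangent cones are thus complementary linear subspaces, which implies $P+Q = \mm$.

Conversely, assume that $P+Q = \mm$. The images of $P$ and $Q$ in $\mm/\mm^2$ have dimensions at most $\height P$ and $\height Q$, and $\height P + \height Q = \dim R$. Therefore, $P$ and $Q$ are generated by complementary parts of a regular system of parameters. The Koszul complex then shows that $\chi(R/P,R/Q) = 1$.
\end{proof}

\begin{remark}
Formulas \eqref{first blowup} and \eqref{second blowup} give a little more than Theorem \ref{lower bound}. In the setting of Section \ref{sect_blowup}, every common tangent direction $y$ satisfies
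$$\chi(R/P,R/Q) \ge e(R/P)\,e(R/Q) + e(\OO_{X,y})\,e(\OO_{X',y}).$$
For plane curves, these are the first two terms of Max Noether's formula. Our proof does not extend directly to longer sequences of blow-ups, because Lemma \ref{strata} and Proposition \ref{factorization}(ii) use the simple shape of the closed fiber.
\end{remark}


\end{document}
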